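# Exponential decay of correlations for two-spin systems on the diluted square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nearest-neighbour spin systems with two states on the graph obtained from $\mathbb Z^2$ by deleting each vertex independently with a fixed positive probability. We prove that, unless the system is the Ising model in zero field, the influence of the boundary condition decays exponentially. This holds at every positive temperature and however small the density of vacancies. It covers the diluted Ising antiferromagnet in any non-zero uniform field, confirming the planar case of a prediction going back to Fishman and Aharony (1979), and the diluted hard-core model at every activity.

A vacancy need not push the system in a definite direction, so the methods developed for the Gaussian random-field Ising model do not apply directly. We replace their change of measure by a fluctuation inequality for local patterns of vacancies that act exactly as external fields.

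## 1 Introduction

Let $0<p<1$, let $\eta=(\eta_x)_{x\in\mathbb Z^2}$ be independent Bernoulli variables of mean $p$, and let $G_\eta$ be the subgraph of $\mathbb Z^2$ induced by the **present** vertices $\{x:\eta_x=1\}$. We write $\mathbf P$ and $\mathbf E$ for probability and expectation over $\eta$. Fix $a,\lambda>0$ and $b\ge0$, and set
$$A(0,0)=a,\qquad A(0,1)=A(1,0)=1,\qquad A(1,1)=b.$$
Let $V\subset\mathbb Z^2$ be finite, with outer vertex boundary $\partial V$, and let $\tau$ assign a state in $\{0,1\}$ to each present vertex of $\partial V$. The **two-spin system** on $V$ with boundary condition $\tau$ is the measure
$$\mu_V^\tau(\sigma)=\frac1{Z_V^\tau}\prod_{x}\lambda^{\sigma_x}\prod_{xy}A(\sigma_x,\sigma_y).$$
Here $x$ ranges over the present vertices of $V$, $xy$ ranges over the edges of $G_\eta$ with an endpoint in $V$, and $\sigma=\tau$ on $\partial V$. There are three classical examples.

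- The **Ising antiferromagnet** at inverse temperature $\beta$ in a uniform field $h$ has $a=b=e^{-2\beta}$ and $\lambda=e^{2h}$.
- The **hard-core model** has $a=1$ and $b=0$.
- The **attractive lattice gas** has $a=1$ and $b>1$.

On the undiluted lattice, each of these has several Gibbs measures for suitable parameters. The systems with $a=b$ and $\lambda=1$ are the **zero-field Ising models**. Their low-temperature order survives dilution whenever $p$ exceeds the site percolation threshold [17].

In this paper we show that the zero-field Ising models are the only two-spin systems whose phase transition survives. The heuristic reason is that vacancies generate an effective random field, and Imry and Ma [19] argued that a random field destroys order in two dimensions.

For the *random-field Ising model* this is now well understood. Aizenman and Wehr [6] proved that the Gibbs measure is unique. For Gaussian fields, rates of decay were obtained by Chatterjee [10] and by Aizenman and Peled [5]. Exponential decay was then proved by Ding and Xia [15] and by Aizenman, Harel and Peled [3].

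Much less is known for dilution. The general theorems of Aizenman and Wehr [6] and of Dario, Harel and Peled [11] control spatial averages of the observable to which the disorder is coupled. For an antiferromagnet in a weak field, the observable coupled to a vacancy is not monotone in the neighbouring spins, and controlling it does not give uniqueness. As far as we know, even uniqueness for this model was open for general $p$, $\beta$ and $h\neq0$. For the hard-core model, Ayuso Ventura, Chiarini, Helmuth and Powell [7] recently adapted the qualitative argument of Aizenman and Wehr to show that disorder prevents crystallization.

Write $\Lambda_n(x)=(x+[-n,n]^2)\cap\mathbb Z^2$ and $\Lambda_n=\Lambda_n(0)$. The **boundary influence** at a present vertex $x\in V$ is
$$m_V(x)=\max_{\tau,\tau'}\bigl|\mu_V^\tau(\sigma_x=1)-\mu_V^{\tau'}(\sigma_x=1)\bigr|,$$
and we set $m_V(x)=0$ if $x$ is absent.

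**Theorem 1.1.** *Let $0<p<1$, $a,\lambda>0$ and $b\geq0$, and suppose that $a\ne b$ or $\lambda\neq1$. Then there are positive constants $c$ and $C$ such that*
$$\mathbf E\bigl[m_{\Lambda_n}(0)\bigr]\le Ce^{-cn}\qquad\text{for every }n\ge1.$$

The theorem excludes critical points as well as phase coexistence.

**Corollary 1.2.** *Under the same hypotheses, the system on $G_\eta$ almost surely has a unique Gibbs measure $\mu$, and*
$$\mathbf E\bigl[\eta_x\eta_y\,|\operatorname{Cov}_\mu(\sigma_x,\sigma_y)|\bigr]\le Ce^{-c\|x-y\|_\infty}\qquad\text{for all }x,y\in\mathbb Z^2.$$

### 1.1 About the proof

**The Gaussian strategy.** The proofs in [3, 15], which build on [5], compare two estimates on the surface tension $T$ of an annulus at scale $R$.

1. Shifting the field by $1/R$ in a box of side $R$ barely changes its law. Hence the total boundary influence in the box is at most of order $RT$.
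2. The surface tension is carried by paths along which the plus and minus states disagree. If these paths have length at least $R^{1+\alpha}$, then $T$ is at most about $R^{-1-\alpha}$ times the total influence.

Together, these turn a bound on the influence into a better bound at a larger scale.

We keep this architecture. We take from [3] the two-replica representation, which has its origins in [8, 20]. We take from [3, 15] the observation that a circuit of disagreement recreates the extreme boundary conditions inside it. The passage from crossing estimates to the length of paths is the method of Aizenman and Burchard [2]. We prove all three in the forms that we need.

**What changes under dilution.** There is now no field to shift. The disorder takes two values and removes interactions, and adding a vertex may favour either phase depending on its surroundings. We deal with this in three steps.

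1. We find two patterns of vacancies in a $10\times10$ tile that differ by exactly an external field at one vertex. We call a tile showing either pattern a *switch*. This is the only step that fails for the zero-field Ising model.
2. We change the relative frequency of the two patterns and obtain a fluctuation inequality for the influence at switches. It is a relative of the square-root estimate of Aizenman, Kesten and Newman [4] in percolation.
3. We show that switches are typically found near every long path of $G_\eta$. This lets us express both estimates in terms of the influence at switches alone.

Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $p,a,b,\lambda$ and may change from line to line.

### 1.2 Comparison to physics predictions

Fishman and Aharony [16] and Cardy [9] argued that a disordered antiferromagnet in a uniform field behaves as a ferromagnet in a random field. This correspondence underlies most experiments on random-field magnets. De Gennes [12] made the analogous proposal for fluids in a rigid random medium. Theorem 1.1 verifies the principal two-dimensional consequence of these predictions for site dilution, without assuming that the field or the dilution is weak.

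We do not obtain a sharp estimate of the correlation length $1/c$. By analogy with the results of Ding and Wirth [14] for Gaussian fields, we expect it to grow as a stretched exponential in $1/(1-p)$ when the undiluted system is ordered. In three dimensions, order is expected to survive weak dilution, as it survives a weak random field [13].

## 2 Disagreement percolation and the surface tension of an annulus

If $ab=1$ then $A$ has rank one and $m_V\equiv0$, so we assume from now on that $ab\neq1$.

We first relabel the states. If $ab>1$, we call state $1$ *plus* and state $0$ *minus*. If $ab<1$, we do the same at even vertices and the opposite at odd vertices. In both cases the weight $W$ of each edge satisfies
$$W(+,-)\,W(-,+)=\kappa\,W(+,+)\,W(-,-),\qquad\text{where }\kappa=\min\{ab,1/(ab)\}\in[0,1).\tag{2.1}$$
The total weight is therefore log-supermodular in $(\sigma,\tau)$. By the four functions theorem [1], $\mu_V^\tau$ is stochastically increasing in $\tau$, and $Z_V^\tau$ is log-supermodular in $\tau$. In particular,
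$$m_V(x)=\mu_V^+(\sigma_x=+)-\mu_V^-(\sigma_x=+).$$

We also use the following form of **finite energy**: changing the state of one vertex to $0$ multiplies the weight of a configuration by at least $c$. It implies that changing one boundary state changes $Z_V^\tau$ by a bounded factor, since we may first set the neighbouring states to $0$.

### 2.1 The two-replica representation

Given $\eta$, sample $\sigma\sim\mu_V^+$ and $\sigma'\sim\mu_V^-$ independently, and **mark** each edge independently with probability $1-\kappa$. A present vertex $x$ is **split** if $\sigma_x=+$ and $\sigma'_x=-$. In particular, the present vertices of $\partial V$ are split.

An edge with an endpoint in $V$ is **open** if it is marked and both its endpoints are split. By convention, edges with no endpoint in $V$ are open. We write $Q_V$ for the resulting law, $\bar Q_V=\mathbf E\,Q_V$ for its average, and $\leftrightarrow$ for connection by open paths.

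**Lemma 2.1.** *The following hold for every $\eta$ and every finite $V$.*

1. *For $x\in V$, we have $m_V(x)=Q_V(x\leftrightarrow\partial V)$.*
2. *If $U\subseteq V$ and $E$ is increasing in the set of open edges, then $Q_V(E)\le Q_U(E)$. If $U_1,\dots,U_k\subseteq V$, the sets $U_i\cup\partial U_i$ are disjoint, and $E_i$ is an increasing event of the edges touching $U_i$, then $Q_V(\bigcap_iE_i)\le\prod_iQ_{U_i}(E_i)$.*
3. *If $x,y\in V$ are adjacent in $G_\eta$, then $m_V(y)\ge c\,m_V(x)$.*

By item 2, $m_V(x)$ is decreasing in $V$. The product bound also holds for $\bar Q$, provided that each $E_i$ depends on $\eta$ only in $U_i\cup\partial U_i$.

*Proof.* 1. Call $(\sigma_x,\sigma_x')$ the type of $x$. Call an edge touching $V$ *locked* if it is marked and its endpoints are both of type $(+,-)$ or both of type $(-,+)$. Consider the joint weight of $\sigma$, $\sigma'$ and the set of locked edges.

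By (2.1), an unlocked edge between two vertices at which the replicas differ has weight $W(+,-)W(-,+)$, whether or not the two types agree. An edge with an endpoint at which the replicas agree keeps its weight when the replicas are exchanged at its other endpoint. Hence *exchanging the replicas on a union of locked clusters preserves the weight*.

Apply this to the locked cluster of $x$ when it avoids $\partial V$. We find that the events $\{x\text{ is split},\,x\nleftrightarrow\partial V\}$ and $\{x\text{ has type }(-,+)\}$ are equally likely. This proves the claim.

2. Condition on both replicas outside $U$, or outside $\bigcup_i U_i$. Then use the Markov property and monotonicity in the boundary condition.

3. Suppose that $x\leftrightarrow\partial V$. If $b>0$, make $y$ split and mark $xy$. If $b=0$, every edge is marked. The vertex $x$ is in state $1$ in exactly one replica, and $y$ is in state $0$ in that replica. In the other replica, put the neighbours of $y$ in state $0$ and $y$ in state $1$. The split neighbours of $y$, including those in $\partial V$, are already in state $0$ there.

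In both cases no open edge is closed, and afterwards $y\leftrightarrow\partial V$. The modification is boundedly many-to-one and multiplies the probability by at least $c$. ∎

We will use the following standard Peierls estimate three times. Sites of $r\mathbb Z^2$ are **separated** if their pairwise $\ell^\infty$-distances are at least $30r$.

**Lemma 2.2.** *There are absolute constants $\varepsilon_*,c_*>0$ with the following property. Let $z\in\mathbb Z^2$ and $n\geq10r$. Suppose that sites of $r\mathbb Z^2\cap\Lambda_{n+r}(z)$ are declared bad at random, in such a way that any $k$ separated sites are all bad with probability at most $\varepsilon_*^k$.*

*Then, with probability at least $1-e^{-c_*n/r}$, every lattice path from $z$ to $\partial\Lambda_n(z)$ visits $\Lambda_r(x)$ before leaving $\Lambda_n(z)$ for at least $c_*n/r$ separated sites $x$ that are not bad.*

*Proof.* The sites whose boxes are visited contain a connected set of $k=\lfloor n/r\rfloor$ sites that includes a fixed site nearest to $z$. There are at most $C_0^k$ choices of such a set together with a subset of it, where $C_0$ is absolute. Any $k/2$ sites contain at least $k/(2\cdot61^2)$ separated ones. So for small $\varepsilon_*$, a union bound shows that with probability at least $1-e^{-k}$ none of these connected sets is half bad. ∎

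### 2.2 Two upper bounds on the surface tension

Let $R\geq20$, and put $\Lambda=\Lambda_{4R}$ and $\mathbb A=\Lambda\setminus\Lambda_R$. Write $Z^{\xi\zeta}$ and $\mu^{\xi\zeta}$ for the partition function and measure on $\mathbb A$ with inner boundary condition $\xi$ and outer boundary condition $\zeta$. Define
$$X=\log\frac{Z_\Lambda^+}{Z_\Lambda^-}\qquad\text{and}\qquad T=\log\frac{Z^{++}Z^{--}}{Z^{+-}Z^{-+}}.$$
Let $\mathcal F$ be the $\sigma$-algebra generated by $\eta$ outside $\Lambda_{R-1}$. The **surface tension** $T$ is $\mathcal F$-measurable.

We can write $Z_\Lambda^\pm=\sum_\xi I(\xi)Z^{\xi\pm}$ with $I\ge0$. The ratio $Z^{\xi+}/Z^{\xi-}$ is increasing in $\xi$ by log-supermodularity. Therefore
$$\log\frac{Z^{-+}}{Z^{--}}\le X\le\log\frac{Z^{-+}}{Z^{--}}+T.\tag{2.2}$$
Thus, given $\mathcal F$, the variable $X$ is confined to an interval of length $T$.

Let $N$ be the maximum number of vertex-disjoint open paths from $\Lambda_{2R}$ to $\partial\Lambda_{3R}$. We always take such paths to meet these two sets only at their endpoints.

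**Proposition 2.3.** *If $\Gamma\subseteq\Lambda_{3R}\setminus\Lambda_{2R}$ meets every lattice path from $\Lambda_R$ to $\partial\Lambda$, then*
$$T\le C\sum_{x\in\Gamma}m_{\mathbb A}(x).\tag{2.3}$$
*Moreover,*
$$T\le C\log R\cdot Q_{\mathbb A}[N].\tag{2.4}$$

*Proof.* Let $U$ be the set of vertices of $\mathbb A\setminus\Gamma$ that can be reached from $\Lambda_R$ without meeting $\Gamma$. For a configuration $\xi$ on $\Gamma$, let $\psi(\xi)=\log(Z_U^{+\xi}/Z_U^{-\xi})$. Then
$$Z^{-+}/Z^{++}=\mu^{++}[e^{-\psi}]\qquad\text{and}\qquad Z^{+-}/Z^{--}=\mu^{--}[e^{\psi}].$$
Jensen's inequality gives $T\le\mu^{++}[\psi]-\mu^{--}[\psi]$. By finite energy, $\psi$ changes by at most $C$ when one state changes. A monotone coupling of $\mu^{++}$ and $\mu^{--}$ now gives (2.3).

When $N=0$, exchange the replicas on the locked clusters of the inner boundary. This is a weight-preserving injection into pairs with boundary conditions $-+$ and $+-$. Hence $T\le-\log Q_{\mathbb A}(N=0)$. This proves (2.4) when $Q_{\mathbb A}[N]\le1/2$.

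Otherwise, let $k=\lfloor2Q_{\mathbb A}[N]\rfloor\geq1$, so that $Q_{\mathbb A}(N\le k)\ge1/2$. When $N\le k$, Menger's theorem provides at most $k$ vertices meeting all the paths in question. Putting them in state $0$ in both replicas makes $N=0$. Finite energy and a count of preimages give $Q_{\mathbb A}(N=0)\ge\frac12(CR^2)^{-k}$, and (2.4) follows. ∎

## 3 A fluctuation inequality

Partition $\mathbb Z^2$ into **tiles** $v+[-4,5]^2$ with centres $v\in10\mathbb Z^2$. Consider three patterns of present vertices in a tile.

- In the *bare* pattern, every vertex of the tile outside $v+[-1,2]^2$ is present. Inside that square, only $v$ and $v-(1,0)$ are present.
- The *leaf* pattern adds $v+(1,0)$ to the bare pattern.
- The *cycle* pattern adds $v+(1,0)$, $v+(1,1)$ and $v+(0,1)$ to the bare pattern.

In each pattern, the present vertices are connected and include the whole outer layer of the tile. The added vertices are attached to the rest of $G_\eta$ only through $v$. Summing over their states therefore multiplies the weight by a positive factor $g(\sigma_v)$. Simulating a field by a pendant graph is a familiar device in the complexity theory of two-spin systems; see, for example, [18].

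**Lemma 3.1.** *If $a\neq b$ or $\lambda\ne1$, then $g(0)\neq g(1)$ for the leaf or for the cycle.*

*Proof.* For the leaf, $g(0)=a+\lambda$ and $g(1)=1+\lambda b$. Suppose that these are equal. Then $\lambda\neq1$, since otherwise $a=b$.

In this case $P(i,j)=A(i,j)\lambda^j/(a+\lambda)$ is a stochastic matrix, with stationary law $\pi$ proportional to $(1,\lambda)$. Its second eigenvalue $\theta=\det P$ is non-zero because $ab\ne1$. For the cycle, $g(i)$ is proportional to
$$P^4(i,i)/\pi_i=1+\theta^4(1-\pi_i)/\pi_i.$$
The two values are $1+\theta^4\lambda$ and $1+\theta^4/\lambda$, which are different. ∎

Fix a pattern given by the lemma. Name it and the bare pattern **low** and **high**, in such a way that passing from low to high multiplies the relative weight of $\{\sigma_v=+\}$ by a constant $\gamma>1$. We call $v$ a **switch** if its tile is low or high. Let $\pi_{\rm lo},\pi_{\rm hi}>0$ be the probabilities of the two patterns, and define
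$$D=\sum_{\text{switches }v\in\Lambda_{R/2}}m_\Lambda(v).$$

For $0\le t\le\pi_{\rm lo}$, obtain $\mathbf P_t$ from $\mathbf P$ by moving probability $t$ from the low pattern to the high pattern, independently in each tile with centre in $\Lambda_{R/2}$. These measures all agree on $\mathcal F$. Each such tile contributes a factor $1+t^2/\pi_{\rm lo}+t^2/\pi_{\rm hi}$ to the second moment of $d\mathbf P_t/d\mathbf P$. By Cauchy–Schwarz, every event $E$ satisfies
$$\mathbf P_t(E)\le e^{Ct^2R^2}\,\mathbf P(E)^{1/2}.\tag{3.1}$$

**Proposition 3.2** (Fluctuation inequality). *For $0\le t\le\pi_{\rm lo}$,*
$$\int_0^t\mathbf E_{t'}[D\mid\mathcal F]\,dt'\le CT\qquad\text{and}\qquad\mathbf E[D\mid\mathcal F]\le CRT.$$

*Proof.* Fix $\eta$ outside the tile of $v$. Let $y^\pm=\mu_\Lambda^\pm(\sigma_v=+)$, computed with the tile low. Making the tile high changes $X$ by
$$\Delta_vX=\log\frac{1+(\gamma-1)y^+}{1+(\gamma-1)y^-}\ge\frac{\gamma-1}{\gamma}\,(y^+-y^-).$$
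It replaces $y^\pm$ by their images under $y\mapsto\gamma y/(1+(\gamma-1)y)$, which is $\gamma$-Lipschitz on $[0,1]$. Hence $\Delta_vX\ge0$, and $\Delta_vX\ge c\,m_\Lambda(v)$ whichever of the two patterns is used to compute $m_\Lambda(v)$. It follows that
$$\frac d{dt}\mathbf E_t[X\mid\mathcal F]=\sum_{v\in10\mathbb Z^2\cap\Lambda_{R/2}}\mathbf E_t[\Delta_vX\mid\mathcal F]\ge c\,\mathbf E_t[D\mid\mathcal F].$$
Integrating and using (2.2) proves the first inequality.

At $t=0$ the derivative also equals $\mathbf E[XS\mid\mathcal F]$, where
$$S=\sum_{v\in10\mathbb Z^2\cap\Lambda_{R/2}}\left(\frac{\mathbf 1(v\text{ high})}{\pi_{\rm hi}}-\frac{\mathbf 1(v\text{ low})}{\pi_{\rm lo}}\right).$$
The variable $S$ is centred, is independent of $\mathcal F$, and has variance at most $CR^2$. By (2.2), $\mathbf E[XS\mid\mathcal F]\le T\,\mathbf E|S|\le CRT$. ∎

We next show that switches detect the influence at most other vertices. Let $\ell$ be a positive multiple of $10$. Call $x$ **$\ell$-remote** if it is joined to $\partial\Lambda_\ell(x)$ in $G_\eta$, but is not joined to any switch by a path of $G_\eta$ inside $\Lambda_\ell(x)$. This event depends only on $\eta$ in $\Lambda_{\ell+10}(x)$.

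**Lemma 3.3.** *We have $\mathbf P(x\text{ is }\ell\text{-remote})\le Ce^{-c\ell}$. Moreover, there is a constant $C_\ell$ such that, if $x$ is not $\ell$-remote and $\Lambda_\ell(x)\subseteq V$, then*
$$m_V(x)\le C_\ell\sum_{\text{switches }v\in\Lambda_\ell(x)}m_V(v).\tag{3.2}$$

*Proof.* Reveal the tile of $x$. Then repeatedly reveal a new tile that is adjacent to the component of $x$ in the revealed part of $G_\eta$. The first $\ell/10-2$ new tiles lie in $\Lambda_\ell(x)$. If $x$ is joined to $\partial\Lambda_\ell(x)$, the exploration cannot stop before revealing that many.

Each new tile is low or high with conditional probability $\pi_{\rm lo}+\pi_{\rm hi}$. When it is, its centre is joined to $x$, because its outer layer is present. This proves the first claim.

If $x$ is not joined to $\partial\Lambda_\ell(x)$ in $G_\eta$, then $m_V(x)=0$. Otherwise, apply Lemma 2.1(3) along a path from $x$ to a switch. ∎

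We abbreviate $m_{\Lambda_s(v)}(v)$ to $m^{(s)}(v)$.

## 4 Tortuosity of disagreement paths

The purpose of this section is to prove the following theorem.

**Theorem 4.1.** *There exist $\ell$ and $\alpha>0$ such that, with $\bar Q_{\mathbb A}$-probability at least $1-Ce^{-c\sqrt R}$, every open path from $\Lambda_{2R}$ to $\partial\Lambda_{3R}$ contains at least $R^{1+\alpha}$ vertices that are not $\ell$-remote.*

We deduce it from a crossing estimate. A rectangle in the plane, of any orientation, is **crossed** if the union of the open edges contains a curve in the rectangle joining its two short sides.

**Proposition 4.2.** *There exist $K',\rho_0<\infty$ and $\delta>0$ such that, for every integer $\rho\ge\rho_0$ and every $10\rho\times\rho$ rectangle with centre $y$,*
$$\bar Q_{\Lambda_{K'\rho}(y)}(\text{the rectangle is crossed})\le1-\delta.$$

### 4.1 From crossing probabilities to lengths

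*Proof of Theorem 4.1 given Proposition 4.2.* Let $H$ be a large integer, let $L=H^3$, and let $\ell\ge L$ be a multiple of $10$ that is large in terms of $H$. Set
$$r_j=\ell L^j\qquad\text{and}\qquad w_j=L^j\Bigl(1+\frac1{10H^2}\Bigr)^j.$$
All paths are self-avoiding. The *weight* of a path is the number of its vertices, other than the last, that are not $\ell$-remote. Weight is additive under concatenation.

Call $x\in r_j\mathbb Z^2$ **$j$-bad** if some open path of weight less than $w_j$ starts in $\Lambda_{r_j}(x)$ and ends on first reaching Euclidean distance at least $r_j$ from its starting point. This is an increasing event of the open edges, and it is determined inside $\Lambda_{10r_j}(x)$. Let
$$\varepsilon_j=\bar Q_{\Lambda_{10r_j}}(0\text{ is }j\text{-bad}).$$
We claim that $\varepsilon_j\le L^{-5}$ for every $j\geq0$.

If the origin is $0$-bad, then $\Lambda_\ell$ contains an $\ell$-remote vertex. So $\varepsilon_0\le C\ell^2e^{-c\ell}\le L^{-5}$ for large $\ell$.

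For the induction step, put $r=r_{j+1}$ and $\rho=r/H$, and work under $\bar Q_{\Lambda_{10r}}$. We exclude two events.

The first is that $\Lambda_{3r}$ contains two separated $j$-bad sites. By Lemma 2.1(2), this has probability at most $CL^4\varepsilon_j^2$.

To define the second, consider the $O(H^4)$ segments of length at least $r/2$ with endpoints in $(\rho/100)\mathbb Z^2\cap[-3r,3r]^2$. For each segment, fix at least $cH$ rectangles of size $10\rho\times\rho$ whose long axes lie in its middle third and whose centres are at least $4K'\rho$ apart. The second event is that, for some segment, all of its rectangles are crossed. By Lemma 2.1(2) and Proposition 4.2, this has probability at most $CH^4(1-\delta)^{cH}$.

Suppose that neither event occurs. Take an open path from $z\in\Lambda_r$ to its first vertex $z'$ at distance at least $r$ from $z$. If the path stayed within distance $\rho/4$ of the line through $z$ and $z'$, it would cross all the rectangles of a segment approximating $[z,z']$. It therefore has a vertex $y$ at distance at least $\rho/4$ from that line, and
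$$|z-y|+|y-z'|\ge\sqrt{r^2+\rho^2/4}\ge r\Bigl(1+\frac1{9H^2}\Bigr).$$

Cut the path at $y$, and subdivide each of the two parts as follows. Let $z_0$ be its first vertex. Let $z_{i+1}$ be the vertex following its last vertex at distance less than $r_j$ from $z_i$, for as long as such a vertex exists.

The points $z_i$ are pairwise at least $r_j$ apart, and consecutive ones are at most $r_j+1$ apart. A part whose endpoints are at distance $d$ therefore has at least $d/(r_j+1)-1$ complete pieces. Each piece has weight at least $w_j$ unless it starts in the box of a $j$-bad site. No two $j$-bad sites are separated, so there are at most $C$ such exceptions. Hence, for large $H$, the whole path has weight at least
$$w_j\left(\frac{L\,(1+1/(9H^2))}{1+1/\ell}-C\right)\ge w_{j+1}.$$
We have shown that
$$\varepsilon_{j+1}\le CL^4\varepsilon_j^2+CH^4(1-\delta)^{cH}.$$
This proves the claim when $H$ is large. We also take $H$ large enough that $L^{-5}\le\varepsilon_*$.

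Now let $R$ be large, and choose $j$ with $\sqrt R/L<r_j\le\sqrt R$. Apply Lemma 2.2 to the $j$-bad sites, with $n=R/2$, at each $z$ with $\|z\|_\infty=2R$. Except with probability $Ce^{-c\sqrt R}$, every open path from $\Lambda_{2R}$ to $\partial\Lambda_{3R}$ contains at least $cR/r_j$ disjoint subpaths of weight at least $w_j$. Since $w_j/r_j$ grows as a positive power of $r_j$, the theorem follows. ∎

### 4.2 Proof of the crossing estimate

Suppose that rectangles were crossed with very high probability. Then the influence of $\partial\Lambda$ would reach the middle of $\Lambda$ almost undiminished, and it would still do so after a perturbation of size $M/R$. For large $M$, this would move $X$ by more than $T$.

*Proof of Proposition 4.2.* We choose a large constant $M$, then a large integer $K\geq10$, then a small $\delta$, and finally $\rho_0$. The constants denoted by $c$, $C$, $c_1$, $C_1$ and $C_2$ do not depend on these choices. Let $\rho\ge\rho_0$, $s=100\rho$ and $R=Ks$.

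Fix a direction, and take a square grid of mesh $4\rho$ parallel to it. To each grid edge associate the $8\rho\times2\rho$ rectangle with the same centre and direction. Consider the $O(K^2)$ such rectangles that meet $[-5R,5R]^2$.

It suffices to prove that one of them is crossed with $\bar Q_\Lambda$-probability at most $1-\delta$. Indeed, the averaged model is invariant under rotation by $\pi/2$ about the origin and under translations in $2\mathbb Z^2$. A crossing of a $10\rho\times\rho$ rectangle also crosses any parallel $8\rho\times2\rho$ rectangle whose centre is within distance $2$ of its own. Lemma 2.1(2) then gives the proposition with $K'=1000K$.

Suppose, then, that each of these rectangles is crossed with probability greater than $1-\delta$. Let $q=q(\eta)$ be the $Q_\Lambda$-probability that all of them are crossed. Markov's inequality gives
$$\mathbf P(q<1/2)\le CK^2\delta.\tag{4.1}$$

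**Step 1: circuits recreate the boundary condition.** We claim that
$$m_\Lambda(v)\ge q\,m^{(s)}(v)\qquad\text{for every }v\in\Lambda_{R/2}.\tag{4.2}$$
Crossings of perpendicular rectangles at a common grid vertex intersect. So when all the rectangles are crossed, $\Lambda_s(v)$ contains an open circuit that surrounds $v$ and is connected to $\partial\Lambda$. The outermost open circuit around $v$ in $\Lambda_s(v)$ is then also connected to $\partial\Lambda$.

The event that a given circuit is the outermost one, and is connected to $\partial\Lambda$, is determined by the states and marks on and outside it. All its vertices are split. The conditional law in its interior $U$ is therefore $Q_U$. So $v$ is connected to the circuit with conditional probability $m_U(v)\ge m^{(s)}(v)$. Lemma 2.1(1) gives (4.2).

**Step 2: the surface tension in terms of switches.** For $B\subseteq\mathbb R^2$, let
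$$Y(B)=\sum_{\text{switches }v\in B}m^{(s)}(v).$$
Put $F=\Lambda_{2R+s}\setminus\Lambda_{2R}$ and $F^+=\Lambda_{2R+2s}\setminus\Lambda_{2R-s}$.

Using Lemma 3.3, fix $\ell_1$ such that $\Lambda_{\ell_1}$ contains an $\ell_1$-remote vertex with probability at most $\varepsilon_*$. In this proof, "remote" means $\ell_1$-remote. Let $\mathscr G$ be the event that every lattice path across $F$ has at least $cs$ non-remote vertices. By Lemma 2.2, we have $\mathbf P(\mathscr G)\ge9/10$ for a suitable $c$ once $\rho_0$ is large.

For $x\in F$, let $d(x)$ be the least number of non-remote vertices on a lattice path in $F$ from its inner layer to $x$. Along a path, $d$ increases by at most one at each step, and only on entering a non-remote vertex. So on $\mathscr G$, each of the disjoint sets
$$\Gamma_i=\{x\in F:\ x\text{ is not remote},\ d(x)=i\},\qquad1\le i\le cs,$$
separates $\Lambda_R$ from $\partial\Lambda$. Average (2.3) over these sets, and apply (3.2) together with $m_{\mathbb A}(v)\le m^{(s)}(v)$. This gives
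$$T\le\frac Cs\,Y(F^+)\qquad\text{on }\mathscr G.\tag{4.3}$$

**Step 3: comparing the annulus with the bulk.** Let $B_1=[0,R/2]\times[0,s]$ and $B_2=[0,s]\times[0,R/2]$. The set $F^+$ is covered by $C_1$ translates of $B_1$ and $B_2$ by vectors of $10\mathbb Z^2$, where $C_1$ is absolute. Let $k\geq0$ be the least number such that
$$\mathbf P\bigl(Y(B_i)>k\bigr)\le\frac1{4C_1}\qquad\text{for }i=1,2.$$
Then $\mathbf P(Y(F^+)\le C_1k)\ge3/4$. By (4.3), the $\mathcal F$-measurable event
$$\mathscr T=\{T\le C_2k/s\}$$
has probability at least $1/2$ for a suitable $C_2$.

We also have $k>0$. Indeed, on $\mathscr G\cap\{q>0\}$ some non-remote vertex of $F$ has $m_\Lambda>0$, and so $Y(F^+)>0$ by (3.2). For small $\delta$, this event has probability greater than $1/4$.

By the minimality of $k$, there is an $i$ with $\mathbf P(Y(B_i)\ge k)\ge1/(4C_1)$. The square $[-R/2,R/2]^2$ contains at least $K/10$ translates of $B_i$, by vectors of $10\mathbb Z^2$, at mutual distance at least $3s$. Their $Y$-values are independent. A Chernoff bound gives $Y(\Lambda_{R/2})\ge2c_1Kk$ with probability at least $1-e^{-cK}$. Combining this with (4.1) and (4.2), we obtain
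$$\mathbf P(D<c_1Kk)\le e^{-cK}+CK^2\delta.\tag{4.4}$$

**Step 4: the perturbation.** By (3.1) and (4.4), we can choose $K$ and $\delta$ in terms of $M$ so that $\mathbf P_t(D<c_1Kk)\le1/4$ for all $t\le M/R$. We take $\rho_0$ large enough that $M/R\le\pi_{\rm lo}$. Since $\mathbf P_t(\mathscr T)=\mathbf P(\mathscr T)\ge1/2$, Proposition 3.2 yields
$$\frac MR\cdot\frac{c_1Kk}4\le\int_0^{M/R}\mathbf E_t\bigl[D\mathbf 1_{\mathscr T}\bigr]\,dt\le C\,\mathbf E\bigl[T\mathbf 1_{\mathscr T}\bigr]\le\frac{CC_2k}s.$$
Since $R=Ks$ and $k>0$, this says that $M\le4CC_2/c_1$. Choosing $M$ larger than this gives a contradiction. ∎

## 5 Proof of the main theorem

We now combine the preceding estimates. The quantity that improves from one scale to the next is the mean influence at a switch,
$$u(n)=\mathbf E\bigl[\mathbf 1(0\text{ is a switch})\,m^{(n)}(0)\bigr].$$

**Lemma 5.1.** *With $\alpha$ as in Theorem 4.1, all sufficiently large $R$ satisfy*
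$$\bar Q_{\mathbb A}[N]\le CR^{1-\alpha}\,u(R/5)+Ce^{-c\sqrt R}\tag{5.1}$$
*and*
$$u(5R)\le CR^{-\alpha}\log R\cdot u(R/5)+Ce^{-c\sqrt R}.\tag{5.2}$$

*Proof.* Let $\ell$ be as in Theorem 4.1. On the event of that theorem, $NR^{1+\alpha}$ is at most the number of vertices $x\in\Lambda_{3R+1}\setminus\Lambda_{2R-1}$ that are not $\ell$-remote and satisfy $x\leftrightarrow\partial\Lambda_{R/4}(x)$. For each $x$ in this region that is not $\ell$-remote, Lemma 2.1 and (3.2) give
$$Q_{\mathbb A}\bigl(x\leftrightarrow\partial\Lambda_{R/4}(x)\bigr)\le m^{(R/4)}(x)\le C_\ell\sum_{\text{switches }v\in\Lambda_\ell(x)}m^{(R/5)}(v).$$
The expected number of these vertices is thus at most $CR^2u(R/5)$. Since $N\le CR$ always, (5.1) follows.

For $v\in\Lambda_{R/2}$ we have $\Lambda\subseteq\Lambda_{5R}(v)$, so $\mathbf E[D]\ge cR^2u(5R)$. Proposition 3.2 and (2.4) give
$$cR^2u(5R)\le\mathbf E[D]\le CR\,\mathbf E[T]\le CR\log R\cdot\bar Q_{\mathbb A}[N].$$
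Substituting (5.1) proves (5.2). ∎

*Proof of Theorem 1.1.* By (5.2), we have $u(25n)\le25^{-3}u(n)+Ce^{-c\sqrt n}$ for all large $n$. Since $u$ is non-increasing, it follows that $u(n)=O(n^{-2})$. By (5.1), $\bar Q_{\mathbb A}(N\geq1)\to0$ as $R\to\infty$. Fix $R$ such that this probability is at most $\varepsilon_*$.

Call $x\in2R\mathbb Z^2$ bad if $\Lambda_{2R}(x)\leftrightarrow\partial\Lambda_{3R}(x)$, and let $n\geq100R$. By Lemma 2.1(2), under $\bar Q_{\Lambda_n}$ the bad sites satisfy the hypothesis of Lemma 2.2, with $r=2R$, $z=0$, and $n/2$ in place of $n$.

Consider an open path from $0$ to $\partial\Lambda_n$. Every site whose box it visits before leaving $\Lambda_{n/2}$ is bad. Lemmas 2.1(1) and 2.2 therefore give
$$\mathbf E\bigl[m_{\Lambda_n}(0)\bigr]=\bar Q_{\Lambda_n}(0\leftrightarrow\partial\Lambda_n)\le e^{-c_*n/(4R)}.$$
Smaller values of $n$ are covered by increasing $C$. ∎

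*Proof of Corollary 1.2.* The influence $m^{(n)}(x)$ decreases in $n$, so by Theorem 1.1 it tends to zero almost surely for every $x$. By monotone coupling, the marginals of any two Gibbs measures on a finite set $B$ are within total variation distance $\sum_{x\in B}m_{\Lambda_n}(x)$ for all large $n$. This proves uniqueness.

If $x\neq y$ are present, conditioning on the states outside $\Lambda_n(x)$ with $n=\|x-y\|_\infty-1$ gives $|\operatorname{Cov}_\mu(\sigma_x,\sigma_y)|\le m^{(n)}(x)$. Taking expectations and applying Theorem 1.1 completes the proof. ∎
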